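# Winding numbers and corner growth in a periodic environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the corner growth model whose Poisson clocks repeat with period $L$. In the plane it is Lam's growth process of $L$-core partitions. Wrapped around a cylinder it becomes the TASEP on a ring, whose height at times of order $L^{3/2}$ follows the Baik–Liu distribution. That distribution does not record how often the geodesic turns around the cylinder. We find the joint limit law of the height and of this winding number, as a local limit theorem with an explicit density built from Fredholm determinants. The same law governs the passage time and the winding number in exponential last passage percolation on a cylinder. We deduce the limit law of the total displacement of a second class particle at the shock. We also obtain the one-point fluctuations of random $L$-cores, which are given by a new deformation of the GUE Tracy–Widom distribution.

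## 1 Introduction

### 1.1 Corner growth with periodic clocks

Our aim is to compute the distribution of the winding number of a geodesic on a cylinder, on the time scale where this number is of order one.

Fix $L\ge3$. A *height function* is a map $h:\mathbb Z\to\mathbb Z$ with $h(x)\equiv x\pmod 2$ and $|h(x)-h(x-1)|=1$. Site $x$ carries a particle if $h(x)<h(x-1)$. Each residue $r\in\mathbb Z/L\mathbb Z$ has an independent Poisson clock of rate one. When it rings, we update

$$h(x)\leftarrow\min\{h(x-1),h(x+1)\}+1\qquad\text{for all }x\equiv r \pmod L.\tag{1.1}$$

Equivalently, each particle at a site $x\equiv r$ jumps to $x+1$ if that site is empty.

Let $h(x,t)$ be the evolution of $h(x,0)=|x|$. It describes the Young diagram

$$\lambda(t)=\{(m,n)\in\mathbb Z_{>0}^2:\ h(m-n,t)\ge m+n\},$$

which gains all its addable boxes of residue $r$ when clock $r$ rings. This is the growth process of $L$-cores of Lam [14], run in continuous time.

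For $0\le N\le L$, put

$$h_N(x,t)=\min_{k\in\mathbb Z}\{h(x-kL,t)+k(L-2N)\}.\tag{1.2}$$

The rule (1.1) commutes with shifts by $L$ and with pointwise minima, the latter being the envelope property of [19]. Hence $h_N$ also evolves by (1.1). Its particle configuration is $L$-periodic, and initially the occupied sites are $-N+1,\dots,0$ modulo $L$. So $h_N$ is the height function of the totally asymmetric simple exclusion process (TASEP) on a ring with $L$ sites and $N$ particles, with periodic step initial condition.

Iterating (1.1) writes the height as a minimum over backward space-time paths. On the cylinder, the index $k$ in (1.2) labels the homotopy class of the path. For $1\le N\le L$, we define the *winding number* $W_N(x,t)$ as the smallest minimizer in (1.2).

### 1.2 Background: the Baik–Liu distribution

Put $\rho=N/L$, $\chi=\rho(1-\rho)$ and

$$\tau_L=\frac{t\sqrt\chi}{L^{3/2}},\qquad \gamma_L=\frac{x-(1-2\rho)t}{L},\qquad s_L(y)=\frac{2\chi t+(1-2\rho)x-y}{2\sqrt{\chi L}}.\tag{1.3}$$

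By *relaxation scaling* we mean that $L\to\infty$, while $N,x,t$ depend on $L$ so that $\rho$ converges in $(0,1)$, $\tau_L\to\tau\in(0,\infty)$ and $\gamma_L\to\gamma\in\mathbb R$. The height fluctuations in this regime were computed by Prolhac [15] and, rigorously, by Baik and Liu.

**Theorem 1.1** (Theorem 3.4 of [4], Theorem 2.1 of [5], Theorem 1.6 of [6]). *Under relaxation scaling, $s_L(h_N(x,t))$ converges in distribution. The limiting distribution function $F_{\rm BL}(\cdot\,;\tau,\gamma)$ is $1$-periodic in $\gamma$. Moreover, $F_{\rm BL}(\tau^{1/3}s;\tau,0)\to F_{\rm GUE}(s)$ as $\tau\to0$.*

Multi-point distributions [5] and general initial conditions [3] are now known as well. Recently Aggarwal, Corwin and Schmid [1] constructed the periodic directed landscape, which couples all initial conditions. Their construction proceeds by gluing and does not produce formulas for the coupling.

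### 1.3 The winding number

The winding of a directed polymer around a cylinder was studied by Brunet [7] in the physics literature. Gu and Komorowski [12] proved a central limit theorem for it when the circumference is fixed and the length tends to infinity. Under relaxation scaling the winding number stays of order one, so a Gaussian limit is not possible. To our knowledge, its limit law has not been found for any model.

The obstacle is that $W_N$ is a two-species observable. Lemma 3.1 shows that

$$2W_N=h_{N-1}-h_N,$$

where the two TASEPs on the right differ by one second class particle. Formulas for a single TASEP give the mean of this difference, but not its law.

We show that the *maximum* of $h_N$ and $h_{N-1}$ has a determinantal distribution function (Theorem 2.1). The two heights have different slopes, so translating the observation point by a period shifts one relative to the other. The law of the maximum at all points therefore determines the joint law at one point. The asymptotics of this joint law give Theorem 2.3, and Theorem 2.5 transfers the result to exponential last passage percolation (LPP).

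### 1.4 Random core partitions

For fixed $L$, Lam [14] proved that a large random $L$-core has a piecewise linear limit shape. Ayyer and Linusson [2] confirmed his conjecture for this shape. As $L\to\infty$ it approaches Rost's parabola [16], the limit shape of ordinary corner growth, where the fluctuations are GUE Tracy–Widom [13].

At times of order $L^{3/2}$ the periodicity of the clocks affects the fluctuations. Theorem 1.1 does not describe them, since $h(x,t)$ is only the term $k=0$ of (1.2). We invert the Legendre transform (1.2) by counting the level crossings of $N\mapsto h_N(x,t)$. This needs the joint law of the value and the slope of that function, which is what Theorem 2.3 provides. The result is Theorem 2.6.

### 1.5 Further related literature

Our determinant is of the type introduced by Schütz [18]. The use of a contour integral over a parameter of the Bethe equation, and the expansion in left and right Bethe roots, follow Baik and Liu [4]; see also [15].

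The Bethe ansatz for one second class particle on a ring is due to Derrida and Evans [10], who obtained the long-time cumulants of its displacement. On the line, two-species transition probabilities with an auxiliary variable for each second class particle were given by de Gier, Mead and Wheeler [9]. The zero of the linear term in (2.1) plays the role of that variable.

The link between second class particles and competition interfaces, used in Section 6, comes from Ferrari and Pimentel [11]. LPP in a periodic environment was used by Schmid and Sly [17] to bound mixing times. A partially asymmetric version of Lam's process is studied in [8].

### 1.6 Notation

For $H$ holomorphic on $(\mathbb C\setminus\{0\})^2$, we write $\operatorname{CT}H$ for the constant term of its Laurent series, and likewise in one variable. For a polynomial $P$ that does not vanish at $0$ or $-1$, $\Gamma_P$ is a positively oriented contour enclosing the zeros of $P$, but neither $0$ nor $-1$. Vertical lines are oriented upwards. The positive constants $c,C$ may change from line to line.

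## 2 Main results

### 2.1 Finite-$L$ distribution

Let $2\le N\le L-1$ and $M=L-N+1$. For $A,B\ne0$, set

$$Q(w)=w^N(1+w)^M,\qquad P(w)=Q(w)-A(1+w)-Bw,\qquad \hat A=(-1)^{N-1}A.\tag{2.1}$$

Note that $P(0)=-A$ and $P(-1)=B$. For $m,n\in\mathbb Z$ and $t\ge0$, define

$$\Phi(m,n)=\mathbb P\big(\max\{h_N(m-n,t),\,h_{N-1}(m-n,t)\}\ge m+n\big).$$

**Theorem 2.1** (Maximum of two coupled heights). *We have*

$$\Phi(m,n)=\operatorname{CT}\ \hat A^{N-n}\det\left[\frac1{2\pi i}\oint_{\Gamma_P}\frac{w^{n+j-l-1}(1+w)^{M-m}e^{tw}}{P(w)}\,dw\right]_{j,l=0}^{N-1}.\tag{2.2}$$

*Moreover, with $x=m-n$ and $y=m+n$,*

$$\begin{aligned}\mathbb P\big(h_N(x,t)=y,\ W_N(x,t)=0\big)={}&\Phi(m+M,n-N+1)+\Phi(m-M+1,n+N)\\&-\Phi(m,n)-\Phi(m+1,n+1).\end{aligned}\tag{2.3}$$

The proof occupies Section 3.

### 2.2 Joint fluctuations under relaxation scaling

For $u\in\mathbb R$ and $|z|=1/100$, let

$$\ell_u(\xi)=\frac{\xi-iu}{1-iu},\qquad \varphi(\xi)=1-z\,\ell_u(\xi)\,e^{\xi^2/2},\qquad f(\xi)=e^{-\tau\xi^3/3+\gamma\xi^2/2+s\xi}.\tag{2.4}$$

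One has $|1-\varphi|\le1/2$ on the strip $|\operatorname{Re}\xi|\le2$, where we use the principal branch of $\log\varphi$. Let $\mathcal R_-$ and $\mathcal R_+$ be the sets of zeros of $\varphi$ in the left and right half-planes. Define

$$\mathcal C(\xi)=\frac1{2\pi i}\int_{i\mathbb R}\frac{\log\varphi(\zeta)}{\zeta-\xi}\,d\zeta,\qquad E=\frac1{2\pi i}\int_{1+i\mathbb R}\Big(\frac{f'(\zeta)}{f(\zeta)}+\mathcal C'(\zeta)\Big)\log\varphi(\zeta)\,d\zeta,$$

and, for $\xi,\xi'\in\mathcal R_-$,

$$K(\xi,\xi')=\frac{f(\xi)e^{2\mathcal C(\xi)}}{\varphi'(\xi)}\sum_{\eta\in\mathcal R_+}\frac{e^{-2\mathcal C(\eta)}}{f(\eta)\varphi'(\eta)(\xi-\eta)(\xi'-\eta)}.$$

We put $D(f,\varphi)=e^E\det(I+K)_{\ell^2(\mathcal R_-)}$, with the determinant defined by its Fredholm series. By the Cauchy–Binet formula,

$$D(f,\varphi)=\sum_{U,V}\mathcal T_{U,V},\qquad \mathcal T_{U,V}=e^E\det\Big[\frac1{\xi-\eta}\Big]^2_{\xi\in U,\eta\in V}\ \prod_{\xi\in U}\frac{f(\xi)e^{2\mathcal C(\xi)}}{\varphi'(\xi)}\prod_{\eta\in V}\frac{e^{-2\mathcal C(\eta)}}{f(\eta)\varphi'(\eta)}.\tag{2.5}$$

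The sum runs over finite sets $U\subset\mathcal R_-$ and $V\subset\mathcal R_+$ of equal size.

**Definition 2.2** (Winding density). For $\tau>0$ and $s,\gamma\in\mathbb R$, write $D_\gamma=D(f,\varphi)$ with $f,\varphi$ as in (2.4), and set

$$p(s;\tau,\gamma)=\int_{\mathbb R}\frac{du}{2\pi}\oint_{|z|=1/100}\frac{dz}{2\pi iz}\,\big(D_{\gamma+1}-2D_\gamma+D_{\gamma-1}\big).$$

Section 4.3 shows that the series and integrals converge absolutely and that $p$ is continuous.

**Theorem 2.3** (Height and winding number). *Assume relaxation scaling and let $k\in\mathbb Z$.*

(a) *If $y\equiv x\pmod 2$ and $s_L(y)\to s$, then*

$$\sqrt{\chi L}\ \mathbb P\big(h_N(x,t)=y,\ W_N(x,t)=k\big)\to p(s;\tau,\gamma-k).$$

(b) *We have $\sum_k\int_{\mathbb R}p(s;\tau,\gamma-k)\,ds=1$. The pair $\big(s_L(h_N(x,t)),W_N(x,t)\big)$ converges in distribution to the law on $\mathbb R\times\mathbb Z$ with density $p(s;\tau,\gamma-k)$.*

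In particular, the Baik–Liu density is the periodization of $p$ in $\gamma$.

Now give second class status to the particle of $h_N$ that starts at $-N+1$. Let $Z_N(t)\in\mathbb Z$ be its position, not reduced modulo $L$.

**Corollary 2.4.** *Under relaxation scaling, $(Z_N(t)-(1-2\rho)t)/L$ converges in distribution. The limit has the continuous distribution function*

$$F_{\rm sc}(\gamma;\tau)=\sum_{k\ge0}\int_{\mathbb R}p(s;\tau,\gamma-k)\,ds.$$

Both statements are established in Section 4.

### 2.3 Exponential LPP on a cylinder

Let $\mathbf v=(M,-N)$. Take $\mathrm{Exp}(1)$ weights on $\mathbb Z^2$ that are invariant under translation by $\mathbf v$ and otherwise independent. Let $T(m,n)$ be the largest weight of an up-right path that ends at $(m,n)$ and starts at $(1,1)+k\mathbf v$ for some $k\in\mathbb Z$. This is the point-to-point passage time on the cylinder $\mathbb Z^2/\mathbb Z\mathbf v$. The maximizing $k$ is almost surely unique, and we call it $\mathcal W(m,n)$.

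**Theorem 2.5.** *Assume relaxation scaling with $x=m-n$, and let $s_L(m+n)\to s$. Then, for each $k\in\mathbb Z$,*

$$\mathbb P\big(T(m,n)\le t,\ \mathcal W(m,n)=k\big)\to\int_{-\infty}^sp(s';\tau,\gamma-k)\,ds'.$$

We derive this in Section 6.

### 2.4 Fluctuations of random cores

**Theorem 2.6.** *Let $L\to\infty$ with $x/t$ converging in $(-1,1)$. Put $\chi=(1-x^2/t^2)/4$ and assume that $t\sqrt\chi/L^{3/2}\to\tau\in(0,\infty)$. Then, for every $s\in\mathbb R$,*

$$\mathbb P\Big(h(x,t)\ge\frac{t^2+x^2}{2t}-2s\sqrt{\chi L}\Big)\to F_{\rm core}(s;\tau):=\sum_{k\ge1}k\int_{\mathbb R}p(s-\tau\theta^2;\tau,2\tau\theta-k)\,d\theta.$$

*The limit is a continuous distribution function.*

**Corollary 2.7.** *For every $\tau>0$ we have $F_{\rm core}(\cdot\,;\tau)\ge F_{\rm BL}(\cdot\,;\tau,0)$, and the two distributions are different. As $\tau\to0$, $F_{\rm core}(\tau^{1/3}s;\tau)\to F_{\rm GUE}(s)$.*

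The proofs are in Section 5.

**Remark 2.8.** We expect that $F_{\rm core}$ also describes exponential LPP in a periodic environment with a prescribed winding number, and that $p$ describes the geodesics of the periodic directed landscape. We do not prove these two statements.

## 3 Proof of the finite-$L$ formula

### 3.1 The winding number and the second class particle

**Lemma 3.1.** *Fix $t$ and omit it from the notation. There are integers $Z_1\ge\dots\ge Z_L$ such that, for all $x$,*

$$W_N(x)=\Big\lfloor\frac{x-Z_N}{L}\Big\rfloor,\qquad h_{N-1}(x)-h_N(x)=2W_N(x),\qquad h(x)=\max_{0\le N\le L}h_N(x).\tag{3.1}$$

*Proof.* Let $\eta$ be the particle configuration of $h$. Both $\eta$ and $\eta(\cdot+L)$ are driven by the same clocks, and each ring preserves the pointwise order of configurations. So $\eta(x)\ge\eta(x+L)$ at all times. It follows that the number $\pi(x)$ of particles in $(x,x+L]$ is nonincreasing, from $L$ at $-\infty$ to $0$ at $+\infty$. Put $Z_N=\min\{x:\pi(x)<N\}$.

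The term of index $k$ in (1.2) exceeds the term of index $k-1$ by $2(\pi(x-kL)-N)$. This increment is nondecreasing in $k$, and it is negative exactly when $x-kL\ge Z_N$. This proves the first identity.

With $N-1$ in place of $N$, the increment is nonpositive under the same condition. So $W_N(x)$ is a minimizer for $N-1$ too, which proves the second identity.

Finally, $h_N\le h$ for all $N$, and $k=0$ is a minimizer when $N=\pi(x)$. ∎

By (3.1), the configuration of $h_N$ is that of $h_{N-1}$ with extra particles on $Z_N+L\mathbb Z$. We have $Z_N(0)=-N+1$. A ring changes $W_N$ on at most one residue class, so it moves $Z_N$ by at most one. Thus $Z_N(t)$ is the position of the second class particle of Section 2.2.

*Proof of (2.3).* Let $a=h_N(x,t)$ and $b=h_{N-1}(x,t)$. Under $x\mapsto x+L$ these heights increase by $L-2N$ and $L-2N+2$. Hence the four values of $1-\Phi$ in (2.3) are, in order,

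$$\mathbb P(a\le y,\,b<y),\quad \mathbb P(a<y,\,b\le y),\quad \mathbb P(a<y,\,b<y),\quad \mathbb P(a\le y,\,b\le y).$$

The right side of (2.3) is therefore $\mathbb P(a=b=y)$, and (3.1) finishes the proof. ∎

### 3.2 The backward equation

Fix $m,n$ and put $x=m-n$, $y=m+n$. Give the particle of $h_N$ at site $a$ the label $n-1+(a-h_N(a))/2$. Labels increase by one from each particle to the next, and jumps preserve them. Let $x+1+X_j$ be the site of particle $j$. Define $X'_j$ in the same way from $h_{N-1}$.

Then $X_{j+N}=X_j+L$ and $X'_{j+N-1}=X'_j+L$. Both $X_j-j$ and $X_j'-j$ are nondecreasing in $j$, and

$$h_N(x)\ge y\iff X_0\ge0,\qquad h_{N-1}(x)\ge y\iff X_0'\ge0.\tag{3.2}$$

Let $J$ be the label of the particle of $h_N$ at $Z_N$. The two heights agree on $[Z_N,Z_N+L)$, so

$$X'_j=X_j\quad\text{for }J<j<J+N,\qquad W_N(x)=\lfloor(-1-X_J)/L\rfloor.\tag{3.3}$$

The pair $(J,X)$ is a Markov chain with the following transitions, each of rate one.

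- If $X_j+1<X_{j+1}$, then $X_j$ and its periodic copies increase by one.
- If $X_{J-1}+1=X_J$, then $J$ decreases by one and $X$ is unchanged.

Initially $J=n-N$, and $X_j-j=-m$ for $J\le j<J+N$.

Put $g_j(w)=w^j(1+w)^{X_j-j}$ and $q_N(w)=w^N(1+w)^{L-N}$. Then $g_{j+N}=q_Ng_j$ and $Q=(1+w)q_N=wq_{N-1}$. Define

$$\mathcal D_t(J,X)=\hat A^{-J}\det\left[\frac1{2\pi i}\oint_{\Gamma_P}g_{J+j}(w)\,w^{-l-1}e^{tw}\frac{Q(w)}{P(w)}\,dw\right]_{j,l=0}^{N-1}.\tag{3.4}$$

This is holomorphic in $A,B\neq0$. At the initial state it is the expression under $\operatorname{CT}$ in (2.2).

**Lemma 3.2.** *For any initial state, $\mathbb E\,\mathcal D_0(J(t),X(t))=\mathcal D_t(J(0),X(0))$.*

*Proof.* The derivative $\partial_t\mathcal D_t$ is the sum, over $J\le j<J+N$, of the expressions obtained by replacing the row $g_j$ with $wg_j$.

If $X_j+1<X_{j+1}$, write $wg_j=(1+w)g_j-g_j$. The contribution is the change of $\mathcal D_t$ when $X_j$ jumps.

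If $X_j+1=X_{j+1}$, then $wg_j=g_{j+1}$. For $j<J+N-1$ two rows coincide, and the contribution vanishes.

In the remaining case $j=J+N-1$ and $X_{J-1}+1=X_J$, so $wg_{J-1}=g_J$. Multiples of $P$ do not contribute to the integrals, and modulo $P$ we have

$$wg_j=Qg_{J-1}-g_j\equiv Ag_{J-1}+(A+B)g_J-g_j.$$

The term with $g_J$ repeats the first row. Moving $Ag_{J-1}$ from the last row to the first produces the factor $\hat A$. The contribution is thus $\mathcal D_t(J-1,X)-\mathcal D_t(J,X)$.

Hence $\mathcal D_t$ solves the backward equation of the chain. The jump rate is at most $N$. After $r$ jumps we have $|\mathcal D_t|\le C^{r+1}$, locally uniformly in $t,A,B$. We may therefore differentiate $t'\mapsto\mathbb E\,\mathcal D_{t-t'}(J(t'),X(t'))$ under the expectation, and this function is constant. ∎

### 3.3 The initial condition

We first treat a single species.

**Lemma 3.3.** *Let $1\le N\le L-1$, and let $X$ be a strictly increasing integer sequence with $X_{j+N}=X_j+L$. For every $J\in\mathbb Z$,*

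$$\operatorname{CT}\ \hat A^{-J}\det\left[\frac1{2\pi i}\oint_{\Gamma_{q_N-A}}g_{J+j}\,w^{-l-1}\frac{q_N}{q_N-A}\,dw\right]_{j,l=0}^{N-1}=\mathbf 1\{X_0\ge0\}.$$

*Proof.* Since $g_{j+N}\equiv Ag_j$ modulo $q_N-A$, the expression does not depend on $J$. Take $J=0$. The $(j,l)$ entry equals

$$\frac1{2\pi i}\Big(\oint_\infty-\oint_0-\oint_{-1}\Big)\frac{A\,g_j\,w^{-l-1}}{q_N-A}\,dw,$$

where the contours are a large circle and small circles around $0$ and $-1$. This is a Laurent polynomial in $A$.

Suppose $X_0\ge0$. Then $g_0,\dots,g_{N-1}$ are polynomials, and there is no pole at $-1$. The large circle gives a polynomial in $A$ that vanishes at $A=0$. As $-A/(q_N-A)=1+O(w^N)$, the circle around $0$ contributes the coefficient of $w^l$ in $g_j$. These coefficients form a unitriangular matrix, so the constant term is $1$.

Suppose $X_0<0$. Then $X_j<L$ for $j<N$, and the large circle gives zero. As $A\to\infty$, the entry tends to the sum of the residues of $g_jw^{-l-1}$ at $0$ and $-1$. For $j=0$ this sum vanishes, because the function is $O(w^{-2})$ at infinity. So the determinant tends to zero, and its constant term is $0$. ∎

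**Lemma 3.4.** *For every state, $\operatorname{CT}\mathcal D_0(J,X)=\mathbf 1\{X_0\ge0\text{ or }X'_0\ge0\}$.*

*Proof.* Writing $\oint_{\Gamma_P}=\oint_\infty-\oint_0-\oint_{-1}$ shows that $\mathcal D_0$ is a Laurent polynomial in $A,B$. The following three cases cover all states.

**Case 1: $X_J-J\ge1-M$.** Here $q_Ng_j$ is regular at $-1$ for all $j\ge J$. So the circle around $-1$ does not contribute, and the entries of (3.4) are polynomials in $B$. At $B=0$ we have $Q/P=q_N/(q_N-A)$. By Lemma 3.3, the constant term is $\mathbf 1\{X_0\ge0\}$.

It remains to see that $X_0'\ge0$ implies $X_0\ge0$. If $W_N(x)\le0$, this follows from (3.1) and (3.2). Otherwise (3.3) gives $X_{J+N}<0$, while $X_{J+N}-(J+N)=X_J-J+M-1\ge0$. Hence $J+N<0$, and the monotonicity of $X_j-j$ gives $X_0\ge0$.

**Case 2: $J\le-1$.** Fix $B\ne0$ and let $A\to0$. One simple zero $w_0=-A/B+O(A^2)$ of $P$ tends to $0$. The other zeros tend to those of $q_{N-1}-B$, and their contribution to the $(j,l)$ entry converges to

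$$\frac1{2\pi i}\oint_{\Gamma_{q_{N-1}-B}}g_{J+j}\,w^{-l-1}\frac{q_{N-1}}{q_{N-1}-B}\,dw.\tag{3.5}$$

The residue at $w_0$ adds a matrix of rank one, with entries

$$-B^{-1}w_0^{\,J+j+(N-1-l)}\,(1+O(A)).$$

Expand the determinant linearly in this rank one matrix and multiply by $\hat A^{-J}$. As $J\le-1$, only the term with $(j,l)=(0,N-1)$ survives in the limit. Its cofactor has the sign $(-1)^{N-1}$.

Put $\hat B=(-1)^{N-2}B$. Since $\hat A/w_0\to\hat B$, we find that $\mathcal D_0$ tends to $\hat B^{-J-1}$ times the determinant of (3.5) over $1\le j\le N-1$ and $0\le l\le N-2$. This limit is the constant term in $A$. By (3.3), it is the expression of Lemma 3.3 for $X'$, with $(N-1,J+1,B)$ in place of $(N,J,A)$. So $\operatorname{CT}\mathcal D_0=\mathbf 1\{X'_0\ge0\}$.

Here $X_0\ge0$ implies $X'_0\ge0$. This is clear if $W_N(x)\ge0$. Otherwise $X_J\ge0$, and $X_0'\ge X'_{J+1}>X_J$.

**Case 3: $J\ge0$ and $X_J-J\le-M$.** We have $X_0\le X_J-J<0$. Since $X'_J=X_{J+N-1}-L<X_J$, also $X'_0\le X_J'-J<0$. We must show that the constant term vanishes.

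Replace $(A,B)$ by $(RA,RB)$ and let $R\to\infty$. The circles around $0$ and $-1$ contribute $O(R^{-1})$. On the large circle, expand

$$\frac QP=\sum_{k\ge0}R^k\Big(\frac{A(1+w)+Bw}{Q}\Big)^k.$$

The $k$-th term is $O(w^{-kL})$, so it contributes to the row $g_j$ only if $X_j-kL\ge0$. That row is therefore $O(R^{d_j-1})$, where $d_j=\#\{k\ge0:X_{j-kN}\ge0\}$. Because $X_0<0$,

$$\sum_{j=J}^{J+N-1}d_j=\#\{j<J+N:X_j\ge0\}\le J+N-1.$$

Together with the factor $\hat A^{-J}$, this gives $\mathcal D_0=O(R^{-1})$. So $\mathcal D_0$ has no homogeneous part of degree zero. ∎

*Proof of (2.2).* Average the identity of Lemma 3.2 over $|A|=|B|=1$, and apply Lemma 3.4 and (3.2). ∎

## 4 Large-$L$ asymptotics

We record how the numerators in (1.3) respond when $\rho$ is replaced by $\rho+d$, with $x,y,t$ fixed:

$$x-(1-2\rho)t\ \text{ changes by }\ 2dt,\qquad 2\chi t+(1-2\rho)x-y\ \text{ changes by }\ -2d\gamma_LL-2d^2t.\tag{4.1}$$

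In Sections 4.1–4.3 we use (1.3) with $L+1$ in place of $L$, so that $N=\rho(L+1)$ and $M=(1-\rho)(L+1)$. By (4.1) this does not affect the limits $\tau,\gamma,s$. With $s_L=s_L(m+n)$, we then have

$$n=\rho^2t-\rho\gamma_L(L+1)-s_L\sqrt{\chi(L+1)},\qquad m=(1-\rho)^2t+(1-\rho)\gamma_L(L+1)-s_L\sqrt{\chi(L+1)}.\tag{4.2}$$

### 4.1 The Bethe roots

Put $\sigma=\sqrt{\chi/(L+1)}$ and $w=-\rho+\sigma\xi$. Let $Q_L(\xi)$ and $f_L(\xi)$ be the functions $Q(w)$ and $w^n(1+w)^{-m}e^{tw}$, each divided by its value at $w=-\rho$. With $\nu_L(\xi)=-\chi/(w(1+w))$, formula (4.2) gives

$$\frac{Q_L'}{Q_L}=-\xi\,\nu_L,\qquad \frac{f_L'}{f_L}=(-\tau_L\xi^2+\gamma_L\xi+s_L)\,\nu_L.\tag{4.3}$$

Hence $\nu_L\to1$, $Q_L\to e^{-\xi^2/2}$ and $f_L\to f$ locally uniformly.

We parametrize $(A,B)$ by $u\in\mathbb R$ and $|z|=1/100$, through

$$A(1+w)+Bw=z\,Q(-\rho)\,\ell_u(\xi).$$

Then $P/Q$ equals $\varphi_L:=1-z\ell_u/Q_L$, which converges to $\varphi$ locally uniformly.

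The linear function above vanishes at $w_u=-\rho+i\sigma u$, so $B/A=-(1+w_u)/w_u$. As $u$ runs through $\mathbb R$, this ratio goes once around the origin in the positive direction. Its logarithmic derivative is $i\sigma\nu_L(iu)/\chi$. For fixed $u$, the parameter $A$ is proportional to $z$. Therefore

$$\operatorname{CT}H=\frac1{\sqrt{\chi(L+1)}}\int_{\mathbb R}\frac{du}{2\pi}\,\nu_L(iu)\oint\frac{dz}{2\pi iz}\,H,\qquad |\nu_L(iu)|\le\frac{\chi}{\chi+\sigma^2u^2}.\tag{4.4}$$

**Lemma 4.1.** *For large $L$, the following hold uniformly in $u$ and $z$.*

(a) *On $|\operatorname{Re}\xi|\le2$ we have $|1-\varphi_L(\xi)|\le\min\{1/2,\,C(1+|\xi|)^{-5}\}$.*

(b) *The function $\varphi_L$ has at most $CR^2$ zeros in $|\xi|\le R$.*

(c) *At every zero, $|\varphi_L'(\xi)|\ge1$, and $w$ lies in a fixed compact subset of $\mathbb C\setminus\{0,-1\}$.*

(d) *At the zeros in the left half-plane, $|f_L(\xi)|\le Ce^{-c|\xi|^3}$. At the zeros in the right half-plane, the same bound holds for $1/f_L$.*

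*Proof.* (a) By Cauchy–Schwarz, $|\ell_u(\xi)|\le(1+|\xi|^2)^{1/2}$. For $|a|\le2$ and $b\in\mathbb R$,

$$|Q_L(a+ib)|\ge|Q_L(a)|\,(1+\sigma^2b^2)^{(L+1)/2}\ge c(1+b^2)^3.$$

This gives the decay. On the strip we also have $|1-\varphi|\le e^2\sqrt5/100<1/5$. The bound $1/2$ follows from this, the decay, and the locally uniform convergence of $Q_L$.

(b) The inequality $|1+a|\le\exp(\operatorname{Re}a+|a|^2/2)$ yields $|Q_L(\xi)|\le e^{|\xi|^2/2}$ on $\mathbb C$. Apply Jensen's formula to $Q_L-z\ell_u$, whose modulus at $0$ is at least $1/2$.

(c) Every zero has $|\operatorname{Re}\xi|>2$. So $|\xi-iu|>2$, and

$$(2+|\xi|)^{-1}\le|\ell_u(\xi)|\le2+|\xi|.\tag{4.5}$$

Write $\log|Q_L|=(L+1)\mathfrak q(w)$, where

$$\mathfrak q(w)=\rho\log\Big|\frac w\rho\Big|+(1-\rho)\log\Big|\frac{1+w}{1-\rho}\Big|.$$

At a zero, $Q_L=z\ell_u$, and hence

$$(L+1)\,|\mathfrak q(w)|\le C+\log(2+|\xi|).\tag{4.6}$$

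We have $|\xi|\le C\sqrt L(1+|w|)$, and $\mathfrak q(w)=\log|w|+O(1)$ at infinity. So (4.6) forces $w$ to be bounded, and then $\mathfrak q(w)\to0$ uniformly. This proves the statement about $w$.

At a zero we also have $\varphi_L'=-\xi\nu_L-1/(\xi-iu)$. Here $|\nu_L|\ge c$, and $\nu_L\to1$ on bounded sets. Since $|\xi|>2$, we get $|\xi\nu_L|\ge3/2$ for large $L$. Thus $|\varphi_L'|\ge1$.

(d) Put

$$\mathfrak f(w)=\rho^2\log\Big|\frac w\rho\Big|-(1-\rho)^2\log\Big|\frac{1+w}{1-\rho}\Big|+\operatorname{Re}(w+\rho).$$

By (4.2), (4.6) and (c), at the zeros we have

$$\log|f_L|=t\,\mathfrak f(w)-\gamma_L\log|Q_L|-s_L\sqrt{\chi(L+1)}\,\log\Big|\frac{(1-\rho)w}{\rho(1+w)}\Big|=t\,\mathfrak f(w)+O(|\xi|).$$

Let $v=w+\rho$. It suffices to show, for zeros with $|\xi|$ larger than a constant, that $\mathfrak f\le-c|v|^3$ on the left and $\mathfrak f\ge c|v|^3$ on the right. Locally, $\mathfrak q$ and $\mathfrak f$ are real parts of holomorphic functions with derivatives $v/(w(1+w))$ and $v^2/(w(1+w))$. In particular,

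$$\mathfrak q=-\frac{\operatorname{Re}v^2}{2\chi}+O(|v|^3),\qquad \mathfrak f=-\frac{\operatorname{Re}v^3}{3\chi}+O(|v|^4).$$

Suppose that $|v|$ is small and $|\xi|$ is large. Then (4.6) makes $|\mathfrak q|/|v|^2$ small. So $\arg v$ is close to $\pm3\pi/4$ on the left and to $\pm\pi/4$ on the right, and the claim follows.

The remaining zeros approach the lemniscate $\{\mathfrak q=0\}$ and stay away from $-\rho$. The lemniscate consists of two loops, symmetric about the real axis, which lie on opposite sides of $\operatorname{Re}w=-\rho$ and meet at $-\rho$. Along it,

$$d\mathfrak f=-\operatorname{Im}v\;d\vartheta,$$

where $\vartheta$ is the harmonic conjugate of $\mathfrak q$. This conjugate increases when a loop is traversed counterclockwise. Starting from $-\rho$, therefore, $\mathfrak f$ strictly decreases along the upper half of the left loop and strictly increases along the upper half of the right loop. The claim follows by symmetry and compactness. ∎

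### 4.2 Reduction to a Fredholm determinant

We define $D(f_L,\varphi_L)$ by (2.5), with $(f_L,\varphi_L)$ in place of $(f,\varphi)$. We keep the notation $\mathcal C$, $E$, $\mathcal R_\pm$ and $\mathcal T_{U,V}$, and identify each root $\xi$ with the corresponding $w$.

**Lemma 4.2.** *For large $L$, the expression under $\operatorname{CT}$ in (2.2) equals $D(f_L,\varphi_L)$.*

*Proof.* The zeros of $P$ are simple by Lemma 4.1(c). By the Cauchy–Binet and Vandermonde formulas, the expression equals $\sum_S\mathcal T(S)$. Here $S$ ranges over the sets of $N$ zeros of $P$, and

$$\mathcal T(S)=\hat A^{N-n}\,\frac{\prod_{w\in S}w^{n-N}(1+w)^{M-m}e^{tw}}{\prod_{w\in S,\ w'\notin S}(w-w')},\tag{4.7}$$

with $w'$ running over the other zeros.

By Lemma 4.1(a) and the argument principle, $|\mathcal R_+|=N$ and $|\mathcal R_-|=M$. Let $P_\pm$ be the monic polynomial with zero set $\mathcal R_\pm$. Put $\varphi_+=P_+/w^N$ and $\varphi_-=P_-/(1+w)^M$. Then $\varphi_L=\varphi_+\varphi_-$, and both factors tend to $1$ at infinity. Cauchy's formula gives

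$$\varphi_+=e^{\mathcal C}\ \text{ for }\operatorname{Re}\xi<0,\qquad \varphi_-=e^{-\mathcal C}\ \text{ for }\operatorname{Re}\xi>0.\tag{4.8}$$

The terms of (2.5) are unchanged by the affine change of variable from $\xi$ to $w$, and by multiplying $f$ by a constant. We may therefore compute in the variable $w$.

*The term $S=\mathcal R_+$.* From $P(0)=-A$ we get $\hat A=\varphi_-(0)\prod_{w\in\mathcal R_+}w$. Therefore

$$\mathcal T(\mathcal R_+)=\varphi_-(0)^{N-n}\prod_{w\in\mathcal R_+}\frac{(1+w)^{-m}e^{tw}}{\varphi_-(w)}=\exp\Big(n\,\mathcal C(0)+\sum_{w\in\mathcal R_+}G(w)-NG(0)\Big),$$

where $G(w)=tw-m\log(1+w)+\mathcal C(w)$. The argument principle and an integration by parts give

$$\sum_{w\in\mathcal R_+}G(w)-NG(0)=\frac1{2\pi i}\int_{\operatorname{Re}w=-\rho+\sigma}G'\log\varphi_L\,dw.$$

By the definition of $\mathcal C$, the term $n\,\mathcal C(0)$ is the same integral with $n/w$ in place of $G'$. Hence $\mathcal T(\mathcal R_+)=e^E$.

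*The other terms.* Write $S=(\mathcal R_+\setminus V)\cup U$, and let $\Delta$ denote the Vandermonde product. Up to a factor independent of $S$, (4.7) equals

$$\Delta(S)^2\prod_{w\in S}\frac{f_L(w)}{w^{2N}\varphi_L'(w)}.$$

The Cauchy determinant formula gives

$$\frac{\Delta(S)^2}{\Delta(\mathcal R_+)^2}=\det\Big[\frac1{w-w'}\Big]^2_{w\in U,\,w'\in V}\ \frac{\prod_{w\in U}P_+(w)^2}{\prod_{w'\in V}P_+'(w')^2}.$$

Substitute $P_+=w^N\varphi_+$ on $U$ and $P_+'=w^N\varphi_L'/\varphi_-$ on $V$. With (4.8), this gives $\mathcal T(S)=\mathcal T_{U,V}$. ∎

### 4.3 The local limit theorem

*Proof of Theorem 2.3(a).* Replacing $(x,y)$ by $(x-kL,\,y-k(L-2N))$ reduces the claim to $k=0$. By (2.3), (4.4) and Lemma 4.2,

$$\sqrt{\chi(L+1)}\ \mathbb P\big(h_N(x,t)=y,\ W_N(x,t)=0\big)=\int_{\mathbb R}\frac{du}{2\pi}\,\nu_L(iu)\oint\frac{dz}{2\pi iz}\,I_L(u,z).\tag{4.9}$$

Here $I_L$ is the signed sum of the four values of $D(f_L,\varphi_L)$ at the four points in (2.3). These points have the same limiting $s$ and $\tau$. Their limiting spatial parameters are $\gamma+1$, $\gamma-1$, $\gamma$ and $\gamma$.

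*Pointwise convergence.* By Lemma 4.1(a) and (4.3), $E$ is uniformly bounded, and so is $\mathcal C$ on $|\operatorname{Re}\xi|\ge1$. By dominated convergence, both tend to their counterparts for $(f,\varphi)$. Hurwitz's theorem and Lemma 4.1(c) show that the zeros of $\varphi$ are simple and that, on bounded sets, the zeros of $\varphi_L$ converge to them.

For $|U|=r$, Hadamard's inequality bounds the squared determinant in (2.5) by $r^r$. With Lemma 4.1(b)–(d), we obtain for every fixed $C_0$

$$\sum_{U,V}|\mathcal T_{U,V}|\prod_{\xi\in U\cup V}C_0|\xi|^4\le C\sum_{r\ge0}\frac{r^rC^{2r}}{(r!)^2}<\infty,\tag{4.10}$$

uniformly in $L,u,z$. So the terms with large $r$, or with a large root, are uniformly negligible. It follows that $I_L\to D_{\gamma+1}-2D_\gamma+D_{\gamma-1}$.

*Domination in $u$.* This step needs the cancellation among the four values. The shifts of $(m,n)$ by $(1-M,N)$ and by $(1,1)$ multiply (4.7) by

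$$\Lambda=\prod_{w\in S}\frac{q_N(w)}A=\prod_{w\in S}\frac{1-w/w_u}{1+w}\qquad\text{and}\qquad\kappa=\hat A^{-1}\prod_{w\in S}\frac w{1+w},$$

respectively. The second form of $\Lambda$ uses $P(w)=0$. The shift by $(M,1-N)$ multiplies (4.7) by $\kappa/\Lambda$. Thus

$$I_L=\sum_{U,V}\mathcal T_{U,V}\,(\Lambda-1)(1-\kappa/\Lambda).\tag{4.11}$$

Put $\varepsilon=\sigma+(1+|u|)^{-1}$. For $S=\mathcal R_+$ we have

$$\Lambda=\frac{\varphi_+(w_u)}{\varphi_+(-1)},\qquad \kappa=\frac1{\varphi_-(0)\,\varphi_+(-1)}.$$

In the variable $\xi$ we have $|\mathcal C(\xi)|\le C/|\operatorname{Re}\xi|$. So (4.8) shows that $\varphi_-(0)$ and $\varphi_+(-1)$ are $e^{O(\sigma)}$. Moreover,

$$\log\varphi_+(w_u)=\frac1{2\pi i}\int_{1+i\mathbb R}\frac{\log\varphi_L(\zeta)}{\zeta-iu}\,d\zeta=O\Big(\frac1{1+|u|}\Big),$$

because $1+|u|\le(2+|\zeta|)|\zeta-iu|$ on this line. So $\Lambda$ and $\kappa$ are $e^{O(\varepsilon)}$ for $S=\mathcal R_+$.

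For general $S$, each root in $U\cup V$ contributes a bounded number of further factors. They are among

$$\ell_u(\xi)^{\pm1},\qquad (1-\sigma\xi/\rho)^{\pm1},\qquad (1+\sigma\xi/(1-\rho))^{\pm1},$$

the normalizing constants cancelling since $|U|=|V|$. By (4.5) and Lemma 4.1(c), each of these factors is $1+O(\varepsilon|\xi|^2)$. Consequently

$$|\Lambda-1|+|1-\kappa/\Lambda|\le C\varepsilon\prod_{\xi\in U\cup V}C|\xi|^2.\tag{4.12}$$

Now (4.10)–(4.12) give $|I_L|\le C\varepsilon^2$. With the bound in (4.4), we get

$$|\nu_L(iu)\,I_L(u,z)|\le\frac C{1+u^2}.$$

Dominated convergence in (4.9) completes the proof. ∎

**Remark 4.3.** The bounds of Lemma 4.1, (4.10) and (4.12) pass to the limit $L\to\infty$, with constants that are locally uniform in $(s,\tau,\gamma)$. So $p$ is well defined and continuous. It is nonnegative by Theorem 2.3(a).

The limit of $\Lambda$ does not depend on $(s,\gamma)$. Taking $s,\gamma$ complex changes $f$ only by a factor $e^{O(|\xi|^2)}$ at the roots, which preserves (4.10). Hence $p$ is entire in $(s,\gamma)$.

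### 4.4 Tightness

We return to (1.3) as stated. We now regard $\rho$ as a reference density, not necessarily a multiple of $1/L$, and let $N$ vary. Put

$$\delta=\frac1{\sqrt{\chi L}},\qquad Y_N=s_L(h_N(x,t)),\qquad N(\theta)=\big\lfloor\rho L+\theta\sqrt{\chi L}\big\rfloor,$$

and write $W_N=W_N(x,t)$. By Lemma 3.1,

$$Y_N-Y_{N-1}=\delta W_N,\qquad\text{and }W_N\text{ is nondecreasing in }N.\tag{4.13}$$

By (4.1), changing the density from $\rho$ to $N(\theta)/L$ changes the limiting parameters by

$$(s,\tau,\gamma)\mapsto(s-\gamma\theta-\tau\theta^2,\ \tau,\ \gamma+2\tau\theta).\tag{4.14}$$

**Lemma 4.4.** *For fixed $\theta$, the variable $Y_{N(\theta)}-\gamma\theta-\tau\theta^2$ converges in distribution to $F_{\rm BL}(\cdot\,;\tau,\gamma+2\tau\theta)$, and $W_{N(\theta)}$ is tight.*

*Proof.* The first claim is Theorem 1.1 combined with (4.14). By (4.13),

$$\frac{Y_{N(\theta)}-Y_{N(\theta-1)}}{\delta\,(N(\theta)-N(\theta-1))}\le W_{N(\theta)}\le\frac{Y_{N(\theta+1)}-Y_{N(\theta)}}{\delta\,(N(\theta+1)-N(\theta))}.$$

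The numerators are tight and the denominators tend to $1$. ∎

*Proof of Theorem 2.3(b) and Corollary 2.4.* Part (a) holds along every admissible sequence, and $p$ is continuous. So the convergence is locally uniform in the parameters. Summing over $y$ gives vague convergence of the joint law, and Lemma 4.4 gives tightness. This proves (b).

By (3.1), $\{Z_N(t)\le x\}=\{W_N(x,t)\ge0\}$. The probability of this event tends to $F_{\rm sc}(\gamma;\tau)$ whenever $\gamma_L\to\gamma$. As the sequence $\gamma_L$ is arbitrary, the limit is continuous in $\gamma$. Tightness of the rescaled $Z_N(t)$ follows from that of $W_N$. ∎

## 5 Proof of the limit theorem for cores

We use the notation of Section 4.4 with $\rho=(1-x/t)/2$. Then $\gamma=0$ and $2\chi t+(1-2\rho)x=(t^2+x^2)/(2t)$. By Lemma 3.1,

$$Y:=s_L(h(x,t))=\min_{0\le N\le L}Y_N.$$

*Proof of Theorem 2.6.* We must find the limit of $\mathbb P(Y\le s)$. Since $h_L(x,t)=-x$, we have $Y_L>s$ for large $L$. The sequence $Y_N$ is convex by (4.13). So $Y\le s$ holds if and only if there is an index $N$ with $Y_{N-1}\le s<Y_N$, and this index is unique. Hence

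$$\mathbb P(Y\le s)=\sum_{N=1}^L\sum_{k\ge1}\mathbb P\big(W_N=k,\ s<Y_N\le s+k\delta\big).\tag{5.1}$$

The variable $Y_N$ takes values in a lattice of spacing $\delta$, and the interval $(s,s+k\delta]$ contains exactly $k$ lattice points. Consecutive values of $N$ correspond to values of $\theta$ at distance $\delta$. By Theorem 2.3(a) and (4.14), the part of (5.1) with $N(-R)<N\le N(R)$ and $k\le R'$ converges to

$$\sum_{1\le k\le R'}k\int_{-R}^Rp(s-\tau\theta^2;\tau,2\tau\theta-k)\,d\theta.$$

By convexity, the rest of (5.1) is at most

$$\mathbb P\big(Y_{N(R)}\le\max\{s,Y_{N(0)}\}\big)+\mathbb P\big(Y_{N(-R)}\le Y_{N(0)}\big)+\mathbb P\big(W_{N(R)}>R'\big).\tag{5.2}$$

Choose $R$ so that $2\tau R$ is an integer. By Lemma 4.4, each of $Y_{N(0)}$ and $Y_{N(\pm R)}-\tau R^2$ has the limit law $F_{\rm BL}(\cdot\,;\tau,0)$. So (5.2) tends to zero if we let $L\to\infty$, then $R'\to\infty$, and then $R\to\infty$. Since $p\ge0$, this proves $\mathbb P(Y\le s)\to F_{\rm core}(s;\tau)$.

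The same argument applies to thresholds that depend on $L$ and converge to $s$. So the limit is continuous.

It remains to check tightness. If $Y_{N(\pm R)}>Y_{N(0)}$, then (4.13) gives

$$Y_{N(0)}-(R+1)\max\{|W_{N(-R)}|,|W_{N(R)}|\}\le Y\le Y_{N(0)}.$$

Hence $Y$ is tight by Lemma 4.4, and $F_{\rm core}$ is a distribution function. ∎

*Proof of Corollary 2.7.* The inequality follows from $Y\le Y_{N(0)}$.

By Remark 4.3 and Theorem 2.3(b), $p$ is nonnegative, real analytic in $(s,\gamma)$ and not identically zero. So it is positive almost everywhere. The nondecreasing function $F_{\rm sc}$ is therefore positive everywhere, and $\mathbb P(W_{N(-1)}\ge1)$ has a positive limit. On this event, $Y\le Y_{N(0)}-1+o(1)$ by (4.13). Thus $\mathbb E[\arctan Y_{N(0)}-\arctan Y]$ stays bounded away from zero, and the two limit laws differ.

For the last claim, note that $Y=Y_{N(0)}$ when $W_{N(0)}=0$. Put $R=1/(2\tau)$. If $W_{N(0)}\ne0$, then (4.13) gives $Y_{N(\pm R)}-Y_{N(0)}\ge R-o(1)$ for one choice of sign. Since $\tau R^2=R/2$, one of the three variables $Y_{N(0)}$ and $Y_{N(\pm R)}-\tau R^2$ then has modulus at least $R/5$. Therefore

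$$0\le F_{\rm core}(s;\tau)-F_{\rm BL}(s;\tau,0)\le3\int_{|s'|\ge1/(10\tau)}dF_{\rm BL}(s';\tau,0).$$

The last assertion of Theorem 1.1 concludes the proof. ∎

## 6 Proof of the limit theorem for exponential LPP

Set $T=0$ at the points that no path reaches. Define a height function $\hat h$ by

$$T(m,n)\le t\iff\hat h(m-n,t)\ge m+n.$$

By the memoryless property, each local minimum of $\hat h$ is raised at rate one, together with its translates by $\mathbf v$.

Following [11], we track the tip $\mathbf c(t)$ of the competition interface. It starts at $(0,N)$, and it moves to whichever of $\mathbf c+(1,0)$ and $\mathbf c+(0,1)$ enters $\{T\le t\}$ first. The tip is always a local maximum of $\hat h$. If $\mathbf c(t)=(a,b)$, we put $Z(t)=a-b+1$ and call $[Z(t),Z(t)+L)$ the *window*. It consists of the sites strictly between the tip and its translate by $\mathbf v$.

**Lemma 6.1.** (a) *The models can be coupled so that, at all times, $Z=Z_N$ and $\hat h=h_N$ on the window.*

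(b) *If $m-n$ lies in the window just before time $T(m,n)>0$, then $\mathcal W(m,n)=0$.*

*Proof.* (a) In both models the window starts at $-N+1$, with heights $|x|$. The window and the heights on it make the following transitions, each at rate one.

- An interior local minimum is raised.
- If the first step goes up, the window moves one site to the right and gains an up step at its right end.
- If the last step goes down, the window moves one site to the left and gains a down step at its left end.

For $h_N$, the last two transitions are the jumps of the second class particle. For $\hat h$, they are the moves of the tip, and the site gained is a translate of the old tip. So the two Markov chains have the same law.

(b) Geodesics from different sources cannot meet. Hence $\mathcal W$ does not decrease when the endpoint moves weakly right and down. We claim that, at all times,

$$\mathcal W(\mathbf c+(1,0))\ge0>\mathcal W(\mathbf c+(0,1)).$$

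Initially these two points can be reached only from the sources $k=0$ and $k=-1$, respectively. Suppose that the tip moves to $\mathbf c+(1,0)$. Then the geodesic to $\mathbf c+(1,1)$ passes through $\mathbf c+(0,1)$, which preserves the second inequality. Monotonicity preserves the first. The other move is symmetric, and the claim follows.

A point added above the window lies weakly right of and below $\mathbf c+(1,0)$. It also lies weakly left of and above $\mathbf c+\mathbf v+(0,1)$. Translation by $\mathbf v$ increases $\mathcal W$ by one, so this point has $\mathcal W=0$. ∎

*Proof of Theorem 2.5.* Put $y=m+n$ and fix $\varepsilon>0$. Let

$$\mathcal A=\{Z_N(t)+\varepsilon L\le x\le Z_N(t)+(1-\varepsilon)L\},\qquad I=[t-L^{3/4},\,t+L^{3/4}].$$

The process $Z_N$ jumps at rate at most two. So, with probability tending to one, it moves by less than $\varepsilon L$ during $I$. By Theorem 1.1 at the two endpoints of $I$, the height $h_N(x,\cdot)$ first reaches $y$ during $I$, again with probability tending to one.

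On the intersection of these two events with $\mathcal A$, the site $x$ stays in the window throughout $I$. Lemma 6.1 then shows that $\mathcal W(m,n)=0$, and that $T(m,n)\le t$ is equivalent to $h_N(x,t)\ge y$.

By the continuity in Corollary 2.4, the probability of $\{W_N(x,t)=0\}\setminus\mathcal A$ vanishes as $L\to\infty$ and then $\varepsilon\to0$. Theorem 2.3(b) therefore gives the case $k=0$ of

$$\liminf_{L\to\infty}\mathbb P(T\le t,\ \mathcal W=k)\ge\int_{-\infty}^sp(s';\tau,\gamma-k)\,ds',$$

$$\liminf_{L\to\infty}\mathbb P(T>t,\ \mathcal W=k)\ge\int_s^\infty p(s';\tau,\gamma-k)\,ds'.$$

Translating $(m,n)$ by $-k\mathbf v$ gives these bounds for every $k$. The events on the left are disjoint, and the right sides add up to one. Hence all these probabilities converge to their lower bounds. ∎
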